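\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tl}{\tilde}
\newcommand{\Lam}{\Lambda}

\title{Ising models under covering maps and an optimal bound for the critical susceptibility of high-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend the covering theorem of Benjamini and Schramm from percolation to the Ising model. The magnetisation of a ferromagnet is at most that of any cover, so passing to a quotient cannot raise the critical temperature. For every proper quotient of $\ZZ^d$, $d\ge2$, the critical temperature drops strictly. We also prove the plateau upper bound for the Ising model on a torus of side $r$ in dimensions $d>4$. With the lower bound of Liu, Panis and Slade, this shows that the critical susceptibility of the torus has order $r^{d/2}$, as predicted by finite-size scaling.
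\end{abstract}
{\small\tableofcontents}

\section{Introduction}\noindent
Quotient graphs have been used to estimate critical points at least since 1985, when Campanino and Russo \cite{CR} compared percolation on $\ZZ^3$ with percolation on the triangular lattice. Benjamini and Schramm \cite{BS} made this into a general theorem in 1996: if $G$ is a quotient of $\tl G$, then $p_c(\tl G)\le p_c(G)$. Martineau and Severo \cite{MS} proved that the inequality is strict under mild conditions. The same comparison, applied to $\ZZ^d$ and a torus, underlies the theory of finite-size scaling for percolation in high dimensions \cite{HH,HMS}.

Consider now the Ising model, in which spins $\sigma_x=\pm1$ on the vertices of a graph have weight $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y)$, and let $\beta_c$ be its critical inverse temperature. Our first problem is to decide whether
\begin{equation}\label{goal}
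\beta_c(\tl G)\le\beta_c(G)
\end{equation}
whenever $\tl G$ covers $G$. The percolation proof explores a cluster in $G$ and copies each edge it reveals to $\tl G$. This needs independence. In the random cluster representation of the Ising model, cycles make their edges more likely to be open, and a cover destroys cycles.

Some comparisons are available in the literature. Fisher's self-avoiding walk bound \cite{Fisher} compares the two-point function of a graph with that of its universal cover. Ruozzi \cite{Ruozzi} compares the partition function of a finite graph with that of any finite cover. Johansson, \"Oberg and Pollicott \cite{JOP} compare the critical temperatures of two long-range chains by folding one onto the other with the map $i\mapsto|i|$. They apply the fold to Bernoulli percolation and return to the Ising model through the domination inequalities of \cite{ACCN}. Their route, combined with \cite{BS}, gives \eqref{goal} with an extra factor $2$. We know of no earlier proof without such a loss.

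Our second problem concerns the torus $(\ZZ/r\ZZ)^d$ with $d>4$. Its susceptibility at $\beta_c(\ZZ^d)$ has been predicted since the 1980s to be of order $r^{d/2}$ \cite{Brezin,BNPY}. Correspondingly, the two-point function should decay like $|x|^{2-d}$ until it levels off at a plateau of height $r^{-d/2}$. Liu, Panis and Slade \cite{LPS} proved the lower bound for the plateau, by comparing random currents on the torus and on $\ZZ^d$. To our knowledge the upper bound has remained open. A comparison that loses a constant factor in $\beta$ says nothing about it.

The results are as follows.

In {\bf Theorem \ref{main}} we show that the magnetisation cannot increase when a ferromagnet is folded onto another, and that the two-point function of the folded model is at most the sum over its lifts. The couplings may have infinite range, and no symmetry is assumed. {\bf Corollary \ref{crit}} gives \eqref{goal}.

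In {\bf Theorem \ref{strict}} we show that \eqref{goal} is strict for two-sheeted coverings which open up a short cycle through every vertex. {\bf Corollary \ref{lattice}} gives strictness for all proper quotients of $\ZZ^d$. In particular, a periodic film has a lower critical temperature than the bulk.

In {\bf Theorem \ref{torus}} we prove the upper bound for the plateau, together with a quartic tail bound for the total spin.

The starting point is the idea of \cite{JOP}, to compare two Ising models along a fold of the vertex set. To avoid the passage through percolation, we sample the two models independently, as in Ginibre's method \cite{Ginibre}, and explore the set where they disagree. A vertex is given its lift when the exploration first reaches it, as in \cite{BS}. A cycle may then fail to close upstairs. But on the explored set the two configurations are opposite, so the edge that closes the cycle can be rewritten as a ferromagnetic coupling upstairs. For the identity map, the explored set is the double random current cluster of \cite{GHS,Aiz}.

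We do not prove strictness for arbitrary coverings. Nor do we settle Watanabe's recent covering conjecture for the first Lee--Yang zero \cite{Wat}, since our argument needs real fields.

\section{Ferromagnets, correlation inequalities and folds}

\subsection{Ferromagnets}
A \emph{ferromagnet} $(V,J,h)$ consists of a countable set $V$, fields $h_x\in[0,\infty)$, and couplings $J_{xy}=J_{yx}\ge0$ for $x\ne y$, with $\sum_yJ_{xy}<\infty$ for each $x$. For finite $\Lam\subset V$, let $\av\cdot_\Lam$ be the probability measure on $\{-1,1\}^\Lam$ with weights
\[
\exp\Big(\sum_{\{x,y\}\subset\Lam}J_{xy}\sigma_x\sigma_y+\sum_{x\in\Lam}h_x\sigma_x\Big).
\]
Replacing $h_x$ by $h_x+\sum_{y\notin\Lam}J_{xy}$ gives the measure $\av\cdot^+_\Lam$. We write $\sigma_A=\prod_{x\in A}\sigma_x$. As $\Lam\nearrow V$, the correlations $\av{\sigma_A}_\Lam$ increase and the correlations $\av{\sigma_A}^+_\Lam$ decrease. The limits define the \emph{free measure} $\mu_{J,h}=\av\cdot$ and the \emph{plus measure} $\av\cdot^+$.

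The critical inverse temperature $\beta_c(V,J)$ is the infimum of those $\beta$ for which $(V,\beta J,0)$ has $\av{\sigma_x}^+>0$ for some $x$. For a locally finite graph we let $J_{xy}$ be the number of edges between $x$ and $y$.

Suppose that $(J,h)$ and $(J',h')$ are ferromagnets on $V$ whose difference is absolutely summable. Then
\begin{equation}\label{tilt}
d\mu_{J',h'}\ \propto\ \exp\Big(\sum_{\{x,y\}}(J'_{xy}-J_{xy})\sigma_x\sigma_y+\sum_x(h'_x-h_x)\sigma_x\Big)\,d\mu_{J,h},
\end{equation}
since this holds in finite volume and the exponent converges uniformly.

\subsection{Correlation inequalities}
We use the following standard facts about finite ferromagnets.
\begin{itemize}
\item Griffiths' inequalities (see \cite{Ginibre}): $\av{\sigma_A}\ge0$ and $\Cov(\sigma_A,\sigma_B)\ge0$. Thus correlations increase with couplings and fields.
\item The GHS inequality \cite{GHS}: $\av{\sigma_x}$ is a concave function of $\varepsilon\ge0$ when the field is $\varepsilon h$.
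\item Lebowitz' inequality \cite{Leb}: in zero field,
\[
\Cov(\sigma_x\sigma_y,\sigma_u\sigma_v)\le\av{\sigma_x\sigma_u}\av{\sigma_y\sigma_v}+\av{\sigma_x\sigma_v}\av{\sigma_y\sigma_u}.
\]
\end{itemize}
We also use the FKG theorem (see \cite[Chapter 2]{Grimmett}). If a positive probability measure on the subsets of a finite set has supermodular logarithm, then increasing functions are positively correlated. The same holds after conditioning on the status of some elements.

\subsubsection{Two copies}\label{copies}
For two configurations $\sigma,\sigma'$, put $s=(\sigma+\sigma')/2$ and $t=(\sigma-\sigma')/2$. Then
\[
\sigma_u\sigma_v+\sigma'_u\sigma'_v=2(s_us_v+t_ut_v),\qquad
\sigma_u\sigma'_v+\sigma'_u\sigma_v=2(s_us_v-t_ut_v).
\]
Let $\sigma,\sigma'$ be independent samples of a finite ferromagnet, and condition on the set $A$ where they agree. Then $s$ on $A$ and $t$ on the complement of $A$ are independent Ising models with couplings $2J$, in the fields $2h$ and $0$ respectively.

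\subsection{Folds}
A \emph{fold} of $(\tl V,\tl J,\tl h)$ onto $(V,J,h)$ is a surjection $\pi:\tl V\to V$ such that
\begin{equation}\label{fold}
\tl h_a\ge h_{\pi(a)}\qquad\text{and}\qquad\sum_{b\in\pi^{-1}(z)}\tl J_{ab}\ge J_{\pi(a)z}
\end{equation}
for all $a\in\tl V$ and all $z\ne\pi(a)$. The fibres may be infinite. We write $\sigma$ for the spins on $V$ and $\tau$ for those on $\tl V$.

Every covering map of graphs is a fold. So is the quotient map for any group of graph automorphisms, when two orbits are joined by a single edge if they have adjacent representatives. This is the setting of \cite{BS}.

\begin{theorem}\label{main}
Let $\pi$ be a fold, and let $\pi(a)=x$. Then
\begin{equation}\label{mag}
\av{\sigma_x}\le\av{\tau_a}\qquad\text{and}\qquad\av{\sigma_x}^+\le\av{\tau_a}^+.
\end{equation}
If $h=0$ and $\tl h=0$, then for every $y\in V$,
\begin{equation}\label{two}
\av{\sigma_x\sigma_y}\le\sum_{b\in\pi^{-1}(y)}\av{\tau_a\tau_b}.
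\end{equation}
\end{theorem}
We give the proof in Section 4. Applying \eqref{mag} to $\beta J$ and $\beta\tl J$ solves the first problem.

\begin{corollary}\label{crit}
If $(\tl V,\tl J,0)$ folds onto $(V,J,0)$, then $\beta_c(\tl V,\tl J)\le\beta_c(V,J)$.
\end{corollary}

For example, if a group has $\ZZ^2$ as a quotient, then each of its Cayley graphs has $\beta_c\le\beta_c(\ZZ^2)=\frac12\log(1+\sqrt2)$. To see this, choose two generators with linearly independent images. The graph they define on $\ZZ^2$ is a disjoint union of square lattices, and the Cayley graph folds onto it.

The inequality \eqref{two} fails for every Potts model with $q>2$ states. Let $\theta$ be the ratio of the two eigenvalues of the transfer matrix, and cover the triangle by $\ZZ$. The two sides of \eqref{two}, read as random cluster connection probabilities, are
\[
\frac{\theta+\theta^2+(q-2)\theta^3}{1+(q-1)\theta^3}\qquad\text{and}\qquad\frac{\theta+\theta^2}{1-\theta^3},
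\]
and the first is larger for small $\theta$.

\section{Quotients of $\ZZ^d$ and an optimal bound on the torus}

\subsection{Strict inequality}
Given a two-sheeted covering $\tl G\to G$, we call a cycle of $G$ \emph{odd} if its lift does not close up. The proof below follows the enhancement scheme of \cite{AG,MS}, with an enhancement that acts on two copies of the model.

\begin{theorem}\label{strict}
Let $\tl G\to G$ be a two-sheeted covering of simple graphs of bounded degree. Assume that $\beta_c(G)<\infty$ and that, for some $L$, every vertex $v$ of $G$ lies on an odd cycle $\mathcal C_v$ of length at most $L$. Then $\beta_c(\tl G)<\beta_c(G)$.
\end{theorem}

\begin{proof}
Write $\beta_c=\beta_c(G)$, which is positive since the degrees are bounded. Let $\beta$ range over $[\beta_c/2,2\beta_c]$. Positive constants $c,C$ depend only on $\beta_c$, $L$ and the degree bound.

Fix a vertex $x$ and a finite set $\Lam_0\ni x$, and let $\Lam$ be the union of the cycles $\mathcal C_w$, $w\in\Lam_0$. For $B\subset\Lam$, let $N(B)$ be the number of $w\in\Lam_0$ with $\mathcal C_w\subset B$. A vertex belongs to at most $n_0$ of these cycles, where $n_0$ does not depend on $\Lam_0$.

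Label the two lifts of each vertex, and put $\eta_e=1$ or $-1$ according as the lifts of the edge $e$ preserve or exchange the labels. For subsets of $\Lam$, define three partition functions at inverse temperature $2\beta$:
\begin{itemize}
\item $Z(B)$ is the free partition function on $B$;
\item $Z^\eta(B)$ is the same with couplings $2\beta\eta_e$;
\item $Z^+(A)$ is the one on $A$ with plus spins outside $\Lam$ and no spins on $\Lam\setminus A$.
\end{itemize}
Let $F(A)$ be the magnetisation at $x$ in the last model, with $F(A)=0$ if $x\notin A$. It increases with $A$. Put $B=\Lam\setminus A$ and
\[
\P_{\beta,\delta}(A)\propto Z^+(A)Z(B)e^{-\delta N(B)},\qquad\Phi(\beta,\delta)=\E_{\beta,\delta}F.
\]
By Section \ref{copies}, $\Phi(\beta,0)=\av{\sigma_x}^+_\Lam$. Likewise, the mean of $F$ under the weights $Z^+(A)Z^\eta(B)$ is the plus magnetisation $\tl m_\Lam(\beta)$ on the preimage of $\Lam$, averaged over the two lifts of $x$.

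\emph{Step 1: $\log\P_{\beta,\delta}$ is supermodular for $0\le\delta\le\delta_0$, where $\delta_0>0$ is a constant.}
Let $u,v\in\Lam\setminus B$ be distinct. Let $\Psi(\lambda,\lambda')$ be the logarithm of the partition function on $B\cup\{u,v\}$ with coupling $\lambda$ on the edges from $u$ to $B$, $\lambda'$ on those from $v$ to $B$, and $2\beta$ on the rest. An isolated vertex contributes a factor $2$ and a leaf a factor $2\cosh2\beta\ge2$. Hence
\begin{equation}\label{second}
\log\frac{Z(B\cup\{u,v\})\,Z(B)}{Z(B\cup\{u\})\,Z(B\cup\{v\})}\ \ge\ \int_0^{2\beta}\!\!\int_0^{2\beta}\partial_\lambda\partial_{\lambda'}\Psi\,d\lambda\,d\lambda'.
\end{equation}
The integrand is the sum of $\Cov(\sigma_e,\sigma_{e'})\ge0$ over edges $e$ from $u$ to $B$ and $e'$ from $v$ to $B$. So $\log Z$ is supermodular. The same argument, with the fields at $u$ and $v$ scaled along with their edges, shows that $\log Z^+$ is supermodular.

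Suppose that a cycle of length at most $L$ in $B\cup\{u,v\}$ passes through $u$ and $v$. Choose $e=yz$ and $e'=y'z'$ as above on this cycle, labelled so that removing them leaves disjoint paths from $y$ to $y'$ and from $z$ to $z'$. Using two copies and Griffiths' first inequality,
\[
\Cov(\sigma_e,\sigma_{e'})=2\,\E\big[(s_yt_z+t_ys_z)(s_{y'}t_{z'}+t_{y'}s_{z'})\big]\ge2\,\E[s_ys_{y'}t_zt_{z'}].
\]
With probability at least $c$, the copies agree on the first path and disagree on the second. If $\lambda,\lambda'\ge\beta$, then on this event the conditional mean of $s_ys_{y'}t_zt_{z'}$ is at least $(\tanh2\beta)^L$. Off this event it is nonnegative. Thus \eqref{second} is at least $c$.

The corresponding second difference of $N$ is at most $n_0$, and it vanishes unless such a cycle exists. So $\log Z-\delta N$ is supermodular for $\delta\le c/n_0$. Taking complements preserves supermodularity, and Step 1 follows.

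\emph{Step 2: $\tl m_\Lam(\beta)\ge\Phi(\beta,\delta_0)$, after decreasing the constant $\delta_0$.}
Let $\phi_B$ be the free random cluster measure on $B$ with $q=2$ and $p=1-e^{-4\beta}$. Let $\mathcal E_B$ be the event that no odd cycle in $B$ is open. Expanding $e^{2\beta\eta_et_ut_v}$ as a multiple of $1+(e^{4\beta}-1)\one\{\eta_et_ut_v=1\}$ gives
\[
R(B):=Z^\eta(B)/Z(B)=\phi_B(\mathcal E_B).
\]
Let $B'=B\cup\{v\}$ with $v\notin B$. The restriction of $\phi_{B'}$ to $B$ dominates $\phi_B$, and $\mathcal E_B$ is decreasing. So $R(B')\le\phi_{B'}(\mathcal E_B)\le R(B)$.

Suppose that $N(B')>N(B)$. Then some $\mathcal C_w\subset B'$ passes through $v$. Open its edges and close all other edges that meet it. This changes a bounded number of edges and maps $\mathcal E_B$ into $\mathcal E_B\setminus\mathcal E_{B'}$. Hence
\[
R(B')\le(1-c)\,\phi_{B'}(\mathcal E_B)\le(1-c)R(B).
\]
For $\delta_0\le c/n_0$, the function $R(B)e^{\delta_0N(B)}$ therefore decreases in $B$, that is, it increases in $A$. Up to normalisation, it is the density of the weights $Z^+(A)Z^\eta(B)$ with respect to $\P_{\beta,\delta_0}$. Step 2 follows from the FKG theorem.

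\emph{Step 3: $\partial_\beta\Phi\le C\,\partial_\delta\Phi$ for $0\le\delta\le\delta_0$.}
Extend $\P=\P_{\beta,\delta}$ by sampling $s$ on $A$ and $t$ on $B$ from their Ising models, with $s=1$ and $t=0$ outside $\Lam$. Then $\Phi=\E s_x$. Put $D_u=\Phi-\E[s_x\mid u\in B]$ for $u\in\Lam$, and $D_u=0$ otherwise.

By FKG we have $D_u\ge0$, and $\Phi-\E[s_x\mid\mathcal C_w\subset B]\ge D_u$ for every $u\in\mathcal C_w$. Also $\P(\mathcal C_w\subset B)\ge c$. Therefore
\[
\partial_\delta\Phi=\sum_{w\in\Lam_0}\P(\mathcal C_w\subset B)\big(\Phi-\E[s_x\mid\mathcal C_w\subset B]\big)\ge\frac cL\sum_{u\in\Lam}D_u.
\]
On the other hand, $\partial_\beta\Phi$ is twice the sum of $\Cov(s_x,s_us_v)+\Cov(s_x,t_ut_v)$ over the edges $uv$ that meet $\Lam$. Given $A$, the spins $s$ and $t$ are independent, and the mean of $t_ut_v$ decreases in $A$. So $\Cov(s_x,t_ut_v)\le0$.

For the other covariance, assume that $u\in\Lam$. Let $\Phi'$ be the mean of $s_x$ when the $s$-coupling on $uv$ is removed. The proof of Step 1 applies to this measure too, and the removal has no effect when $u\in B$. So FKG gives $\Phi'\ge\E[s_x\mid u\in B]$, that is, $\Phi-\Phi'\le D_u$. Since
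\[
e^{-2\beta s_us_v}=1-s_us_v\sinh2\beta+s_u^2s_v^2(\cosh2\beta-1),
\]
we have
\[
(\Phi-\Phi')\,\E e^{-2\beta s_us_v}=\sinh2\beta\,\Cov(s_x,s_us_v)-(\cosh2\beta-1)\Cov(s_x,s_u^2s_v^2).
\]
Moreover $s_u^2s_v^2=1-\one_{u\in B}-\one_{v\in B}+\one_{u,v\in B}$, so FKG gives $\Cov(s_x,s_u^2s_v^2)\le D_u+D_v$. Thus $\Cov(s_x,s_us_v)\le C(D_u+D_v)$. Summing over the edges proves Step 3.

To finish, let $\varepsilon=\min(\delta_0/C,\beta_c)$. By Step 3, $\Phi$ does not increase along the segment from $(\beta_c-\varepsilon/2,\delta_0)$ to $(\beta_c+\varepsilon/2,0)$. By Step 2,
\[
\tl m_\Lam(\beta_c-\varepsilon/2)\ge\Phi(\beta_c+\varepsilon/2,0).
\]
Choose $x$ with positive magnetisation at $\beta_c+\varepsilon/2$, and let $\Lam_0$ exhaust $G$. This gives $\beta_c(\tl G)\le\beta_c-\varepsilon/2$.
\end{proof}

\begin{corollary}\label{lattice}
Let $d\ge2$ and let $\Gamma\ne\{0\}$ be a subgroup of $\ZZ^d$. Then $\beta_c(\ZZ^d)<\beta_c(\ZZ^d/\Gamma)$, even when multiple edges of the quotient are retained.
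\end{corollary}

\begin{proof}
Choose $w\in\Gamma$ with $|w|_1\ge3$, and consider the folds
\[
\ZZ^d\to\ZZ^d/2\ZZ w\to\ZZ^d/\ZZ w\to\ZZ^d/\Gamma.
\]
The middle one is a two-sheeted covering of simple graphs, and a shortest path from $v$ to $v+w$ projects to an odd cycle. If $\beta_c(\ZZ^d/\ZZ w)<\infty$, apply Theorem \ref{strict} to the middle fold and Corollary \ref{crit} to the other two. Otherwise Corollary \ref{crit} gives $\beta_c(\ZZ^d/\Gamma)=\infty$, while $\beta_c(\ZZ^d)<\infty$.
\end{proof}

\subsection{The torus plateau}
From now on $\beta_c=\beta_c(\ZZ^d)$. Let $G_\beta(x)=\av{\sigma_0\sigma_x}$ be the two-point function on $\ZZ^d$ in zero field, and $\chi(\beta)=\sum_xG_\beta(x)$. Let $M(\beta,h)$ be the magnetisation in the uniform field $h>0$. Write $G^r_\beta$, $\chi^r$ and $M^r$ for the same quantities on $\TT_r=(\ZZ/r\ZZ)^d$. We represent points of $\TT_r$ in $(-r/2,r/2]^d$, and $|x|$ is the maximum norm.

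We use the following results on $\ZZ^d$. The inequalities of Messager and Miracle-Sol\'e \cite{MMS} imply that
\begin{equation}\label{mms}
G_\beta(y)\le G_\beta(z)\qquad\text{whenever }|y|\ge d|z|.
\end{equation}
For $d>4$ there is a constant $C$ such that, for all $\beta<\beta_c$ and $h>0$,
\begin{equation}\label{known}
G_\beta(x)\le\frac C{(1+|x|)^{d-2}},\qquad\chi(\beta)\le\frac C{\beta_c-\beta},\qquad M(\beta_c,h)\le Ch^{1/3}.
\end{equation}
The first is the pointwise form of the infrared bound \cite{FSS,Sokal}. The second is due to Aizenman \cite{Aiz}, and the third to Aizenman and Fern\'andez \cite{AF}.

Liu, Panis and Slade \cite{LPS} proved, for $d>4$ and large $r$, that $G^r_\beta$ is bounded below by a plateau of height $cr^{-d/2}$ at $\beta=\beta_c-Cr^{-d/2}$, for suitable constants $c,C>0$. By monotonicity in $\beta$,
\begin{equation}\label{lower}
\chi^r(\beta_c)\ge cr^{d/2}.
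\end{equation}

\begin{theorem}\label{torus}
Let $d\ge2$ and $r\ge4d$. For all $\beta<\beta_c$,
\begin{equation}\label{sub}
G^r_\beta(x)\le G_\beta(x)+(8d)^d\,\frac{\chi(\beta)}{r^d}.
\end{equation}
If $d>4$, there are constants $c,C>0$, depending only on $d$, such that for all $\beta\le\beta_c$ the total spin $S$ on $\TT_r$ satisfies
\begin{equation}\label{tail}
\P\big(|S|\ge\lambda r^{3d/4}\big)\le2e^{-c\lambda^4},\qquad\lambda>0,
\end{equation}
and
\begin{equation}\label{plateau}
G^r_\beta(x)\le\frac C{(1+|x|)^{d-2}}+\frac C{r^d}\min\Big\{\frac1{\beta_c-\beta},\,r^{d/2}\Big\}.
\end{equation}
In particular, for $d>4$ and large $r$, we have $cr^{d/2}\le\chi^r(\beta_c)\le Cr^{d/2}$.
\end{theorem}

\begin{proof}
The projection $\ZZ^d\to\TT_r$ is a fold, so \eqref{two} gives
\[
G^r_\beta(x)\le\sum_{u\in\ZZ^d}G_\beta(x+ru).
\]
Let $k=\lfloor r/4d\rfloor\ge r/8d$. If $u\ne0$ and $z\in ku+[0,k)^d$, then
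\[
d|z|\le2dk|u|\le r|u|/2\le|x+ru|.
\]
By \eqref{mms}, $G_\beta(x+ru)$ is at most the average of $G_\beta$ over this cube. The cubes are disjoint, which proves \eqref{sub}.

Now let $d>4$ and $\beta\le\beta_c$. By \eqref{mag} and \eqref{known},
\[
\frac d{dh}\log\E e^{hS}=r^dM^r(\beta,h)\le r^dM(\beta_c,h)\le Cr^dh^{1/3}.
\]
Hence $\E e^{hS}\le\exp(C_1r^dh^{4/3})$ for all $h>0$. Markov's inequality with $h=(\lambda/2C_1)^3r^{-3d/4}$, and the symmetry of $S$, give \eqref{tail}. It follows that
\begin{equation}\label{chi}
\chi^r(\beta)=r^{-d}\,\E S^2\le Cr^{d/2}.
\end{equation}
With \eqref{lower}, this is the last assertion of the theorem.

It remains to prove \eqref{plateau}. For $\beta\le\beta_0:=\beta_c-r^{-d/2}$ it follows from \eqref{sub} and \eqref{known}. For larger $\beta$ we integrate a differential inequality across the critical window, much as is done for percolation in \cite{HMS}. Put
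\[
g(x)=(1+|x|)^{2-d}+r^{-d/2},\qquad U(\beta)=\max_{x\in\TT_r}G^r_\beta(x)/g(x),
\]
so that $U(\beta_0)\le C$. By Lebowitz' inequality,
\[
\partial_\beta G^r_\beta(x)\le\sum_{u\in\TT_r}\sum_{v\sim u}G^r_\beta(u)\,G^r_\beta(x-v).
\]
In each term $|u|+|x-v|\ge|x|-1$, so one of the two factors is at most $2^{d-2}U(\beta)g(x)$. Summing the other factor and using \eqref{chi} gives
\[
\partial_\beta G^r_\beta(x)\le Cr^{d/2}U(\beta)g(x).
\]
Thus $U(\beta)\le U(\beta_0)+Cr^{d/2}\int_{\beta_0}^\beta U$ on $[\beta_0,\beta_c]$. This interval has length $r^{-d/2}$, so Gronwall's lemma gives $U(\beta_c)\le e^CU(\beta_0)$.
\end{proof}

\section{The exploration of the two models}

We prove Theorem \ref{main} by induction on the number of vertices that have not been explored. The induction needs a statement about every stage of the exploration.

\subsection{Partial lifts}
In this subsection $V$ is finite and $\tl V$ is countable. We fix $\pi:\tl V\to V$ and fields with $\tl h\ge h\circ\pi\ge0$, and let the couplings vary.

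A \emph{partial lift} is a set $K\subset V$ together with a map $\ell:K\to\tl V$ such that $\pi(\ell(v))=v$ for all $v\in K$. It defines the event
\[
\Omega(K,\ell)=\{(\sigma,\tau):\ \sigma_v=-\tau_{\ell(v)}\text{ for all }v\in K\}.
\]
A pair of ferromagnetic couplings $(J,\tl J)$ is \emph{adapted} to $(K,\ell)$ if
\begin{equation}\label{adapted}
\sum_{b\in\pi^{-1}(z)}\tl J_{ab}\ge J_{\pi(a)z}
\end{equation}
for every $a\in\ell(K)\cup\pi^{-1}(V\setminus K)$ and every $z\in V\setminus K$ with $z\ne\pi(a)$. Extending a partial lift only removes conditions, so the pair stays adapted.

Let $\mathcal P$ be the set of polynomials in the spins $\tau$ with nonnegative coefficients. It is closed under products.

\begin{lemma}\label{key}
Let $(J,\tl J)$ be adapted to $(K,\ell)$, and let $\E$ denote expectation under $\mu_{J,h}\otimes\mu_{\tl J,\tl h}$. Then
\[
\E\big[\one_{\Omega(K,\ell)}\,f(\tau)\big]\ge0\qquad\text{for all }f\in\mathcal P.
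\]
\end{lemma}

\begin{proof}
Write $\Omega=\Omega(K,\ell)$.

Suppose first that $J_{uz}=0$ for all $u\in K$ and $z\notin K$. Then the law of $\sigma$ on $K$ is $\av\cdot_K$. Substituting $\sigma_v=-\tau_{\ell(v)}$ in its weights shows that $\E[\one_\Omega f]$ is a positive multiple of
\[
\int f(\tau)\exp\Big(\sum_{\{u,v\}\subset K}J_{uv}\tau_{\ell(u)}\tau_{\ell(v)}-\sum_{v\in K}h_v\tau_{\ell(v)}\Big)\,d\mu_{\tl J,\tl h}(\tau).
\]
By \eqref{tilt}, this is a positive multiple of the mean of $f$ in a new model on $\tl V$. In that model the coupling between $\ell(u)$ and $\ell(v)$ is raised by $J_{uv}$, and the field at $\ell(v)$ is $\tl h_{\ell(v)}-h_v\ge0$. It is a ferromagnet, so the mean is nonnegative by Griffiths' first inequality.

This covers the case $K=V$, and we proceed by induction on $|V\setminus K|$. For $u\in K$ and $z\notin K$, use \eqref{adapted} to write
\[
J_{uz}=\sum_{b\in\pi^{-1}(z)}c_{ub},\qquad0\le c_{ub}\le\tl J_{\ell(u)b}.
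\]
List the pairs $(u,b)$ with $u\in K$ and $\pi(b)\notin K$ as a finite or infinite sequence $(u_i,b_i)$, $i\ge1$. Put $z_i=\pi(b_i)$, $c_i=c_{u_ib_i}$ and
\[
X_i=c_i\big(\sigma_{u_i}\sigma_{z_i}+\tau_{\ell(u_i)}\tau_{b_i}\big).
\]
Note that $\sum_ic_i<\infty$.

Let $(J^i,\tl J^i)$ be obtained from $(J,\tl J)$ by subtracting $c_j$ from both $J_{u_jz_j}$ and $\tl J_{\ell(u_j)b_j}$, for each $j\le i$. Let $\E_i$ be the corresponding product expectation, and let $\E_\infty$ be the one in which all the subtractions have been made. All these couplings are nonnegative. They are also adapted to $(K,\ell)$. Indeed, for $a\in\ell(K)$ the two sides of \eqref{adapted} decrease by the same amount, and for $\pi(a)\notin K$ neither side changes.

By \eqref{tilt}, there are constants $\kappa_i>0$, $i\ge0$, with
\[
\kappa_i\,\E_i[\,\cdot\,]=\E_\infty\Big[\,\cdot\,\exp\Big(\sum_{j>i}X_j\Big)\Big].
\]
The telescoping series
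\[
\exp\Big(\sum_{j\ge1}X_j\Big)=1+\sum_{i\ge1}\big(e^{X_i}-1\big)\exp\Big(\sum_{j>i}X_j\Big)
\]
converges uniformly. Since $\E_0=\E$, it gives
\begin{equation}\label{expand}
\kappa_0\,\E[\one_\Omega f]=\E_\infty[\one_\Omega f]+\sum_{i\ge1}\kappa_i\,\E_i\big[\one_\Omega\,(e^{X_i}-1)f\big].
\end{equation}
Under $\E_\infty$ there are no couplings between $K$ and $V\setminus K$. So the first term is nonnegative, by the case already treated.

On $\Omega$ we have $X_i=c_i\tau_{\ell(u_i)}(\tau_{b_i}-\sigma_{z_i})$. This vanishes if $\sigma_{z_i}=\tau_{b_i}$, and equals $2c_i\tau_{\ell(u_i)}\tau_{b_i}$ if $\sigma_{z_i}=-\tau_{b_i}$. Let $K_i=K\cup\{z_i\}$, and extend $\ell$ to $\ell_i$ by $\ell_i(z_i)=b_i$. Then
\[
\one_\Omega\,(e^{X_i}-1)=\one_{\Omega(K_i,\ell_i)}\big(\cosh2c_i-1+\tau_{\ell(u_i)}\tau_{b_i}\sinh2c_i\big).
\]
The last factor belongs to $\mathcal P$, and $(J^i,\tl J^i)$ is adapted to $(K_i,\ell_i)$. By the induction hypothesis, every term of the sum in \eqref{expand} is nonnegative.
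\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose first that $V$ is finite. Take $K=\{x\}$ and $\ell(x)=a$. The couplings are adapted by \eqref{fold}, and $\tau_a-\sigma_x=2\tau_a\one_{\Omega(K,\ell)}$. Lemma \ref{key} with $f=\tau_a$ gives
\begin{equation}\label{finite}
\av{\sigma_x}\le\av{\tau_a}.
\end{equation}

Now let $V$ be arbitrary. For finite $\Lam\ni x$, the restriction of $\pi$ to $W=\pi^{-1}(\Lam)$ is a fold onto $\Lam$. By \eqref{finite}, $\av{\sigma_x}_\Lam$ is at most the free magnetisation at $a$ in $W$, which is at most $\av{\tau_a}$. Letting $\Lam\nearrow V$ proves the first inequality in \eqref{mag}.

For the second, fix a finite set $\tl\Lam\ni a$ in $\tl V$, and put $\Lam=\pi(\tl\Lam)$ and $W=\pi^{-1}(\Lam)$. Give $\Lam$ and $W$ the fields
\[
h_v+\sum_{z\notin\Lam}J_{vz}\qquad\text{and}\qquad\tl h_b+\sum_{b'\notin W}\tl J_{bb'}.
\]
By \eqref{fold}, the restriction of $\pi$ is still a fold. So \eqref{finite} bounds $\av{\sigma_x}^+_\Lam$ by the free magnetisation at $a$ in $W$ with these fields. Fixing the spins of $W\setminus\tl\Lam$ at $+1$ can only increase that magnetisation. Hence
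\[
\av{\sigma_x}^+\le\av{\sigma_x}^+_\Lam\le\av{\tau_a}^+_{\tl\Lam},
\]
and we let $\tl\Lam\nearrow\tl V$.

Finally, let $h=0$ and $\tl h=0$, and let $\Lam$ be a finite set containing $x$ and $y$. Put a field $\varepsilon>0$ at $y$ and at every point of $\pi^{-1}(y)$. The magnetisation at $x$ in $\Lam$ is then $\av{\sigma_x\sigma_y}_\Lam\tanh\varepsilon$. In any finite volume of $\tl V$, the GHS inequality bounds the magnetisation at $a$ by $\varepsilon$ times its derivative at $\varepsilon=0$. Therefore \eqref{finite} gives
\[
\av{\sigma_x\sigma_y}_\Lam\tanh\varepsilon\le\varepsilon\sum_{b\in\pi^{-1}(y)}\av{\tau_a\tau_b},
\]
with both correlations taken in zero field. Divide by $\varepsilon$, and let $\varepsilon\to0$ and then $\Lam\nearrow V$. This proves \eqref{two}. \qed

\end{document}
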